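\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\a{\alpha}
\def\b{\beta}
\def\d{\delta}
\def\e{\varepsilon}
\def\G{\Gamma}
\def\O{\Omega}
\def\R{\mathbb R}
\def\H{\mathcal H}
\def\S{\mathcal S}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\B{\mathbf B}
\def\C{\mathbf C}
\def\spt{{\rm spt}\,}
\def\reg{{\rm reg}\,}
\def\sing{{\rm sing}\,}
\def\dist{{\rm dist}\,}

\title[Stable interfaces without a total energy bound]{Stable phase interfaces without a bound on the total energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength\parskip{5pt}
\begin{abstract}
We prove that the interfaces of a stable critical point of the van der Waals--Cahn--Hilliard energy decouple, in every dimension and with no hypothesis on the energy. As a consequence, any sequence of connected interfaces of bounded energy converges to a stable minimal hypersurface which is smooth away from a closed set of co-dimension $\geq 7$, however many other interfaces are present and however large their energy is.

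If each interface has bounded energy, but their number is unrestricted, the limit is a stable minimal lamination. The singular sets of all its leaves together form a closed set of dimension at most $n-8$, where $n$ is the ambient dimension.
\end{abstract}
\maketitle

\section{Introduction}
Let $\O\subset\R^n$ ($n\geq2$) be an open ball and let $W$ be a double-well potential with wells at $\pm1$. For $\e>0$ and $U\subset\O$ put
\[
E_\e(u;U)=\int_U\frac{\e|\nabla u|^2}{2}+\frac{W(u)}{\e}\,dx .
\]
For small $\e$, a critical point $u$ of $E_\e$ is expected to be close to $\pm1$ except on a number of thin layers, its interfaces, which approximate minimal hypersurfaces.

This picture is well understood when the \emph{total} energy stays bounded as $\e\to0^+$. L.~Modica (\cite{Modica}) and P.~Sternberg (\cite{Sternberg}) treated minimizers. J.~Hutchinson and Y.~Tonegawa (\cite{HT}) proved that general critical points converge to stationary integral varifolds. For stable critical points, Tonegawa (\cite{T}) showed that the limit is stable, and Tonegawa and N.~Wickramasekera (\cite{TW}) showed that it is smooth away from a set of dimension at most $n-8$. The last result underlies M.~Guaraco's phase-field construction of min-max hypersurfaces (\cite{Guaraco}).

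Stability, however, does not bound the energy in a ball: the method of \cite{KS} produces stable critical points with any number of nearly parallel interfaces. In low dimensions this difficulty has recently been overcome for $W(t)=(1-t^2)^2/4$. Stable entire solutions were shown to be one-dimensional, with no growth assumption, for $n=3$ in \cite{CFFFS,L1} and for $n\leq7$ in \cite{OpenAI}; see \cite{FS,L2} for the case of Euclidean energy growth. Together with the estimates of K.~Wang and J.~Wei (\cite{WW}), this gives curvature bounds for $n\leq7$ which do not involve the energy. For $n\geq8$ singularities occur and no such curvature bounds hold. Z.~Long and W.~Zou (\cite{LZ}) prove energy bounds for \emph{entire} solutions, but these describe an interface only at scales comparable to $\e$. As far as we know, all local regularity theorems for limit-interfaces in dimensions $n\geq8$ require a bound on the total energy.

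Here we show that the energy of one interface is irrelevant to the regularity of another. Specifically, we prove (Theorems~\ref{main} and~\ref{lam} below) that \emph{in every dimension, any sequence of connected interfaces of stable critical points, whose own energy is bounded, subconverges to a stable minimal hypersurface with singular set of dimension at most $n-8$; and if all the interfaces are of this kind, then, regardless of their number, they subconverge to a stable minimal lamination whose entire singular set has dimension at most $n-8$.} The bound on the energy of an individual interface remains a hypothesis. Our results thus fall short of a regularity theorem with no energy hypothesis at all, which we have not been able to prove.

The obstacle to studying one interface alone is that it does not solve the equation by itself. Its neighbors exert a force on it, and cutting them off in the stability inequality produces an error as large as the main terms. For smooth nearly flat sheets, this interaction is described by the Toda system of \cite{WW} (see also \cite{CM}), but no smoothness is available here. The new ingredient is a decoupling theorem (Theorem~\ref{dec}), which needs neither smoothness nor an energy bound. We keep $u$ on the core of the chosen interface and erase all the others by solving an auxiliary problem. The price is a forcing term. It has a sign, and because of this sign it appears on the favorable side of the stability inequality, where it absorbs the other errors.

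The passage to the limit then uses known ideas. The treatment of the discrepancy follows \cite{T}, integrality is obtained from level sets as in A.~De Rosa and A.~Pigati (\cite{DP}), and junctions are excluded by the slicing idea of \cite{TW}. Regularity comes from the theorem of Wickramasekera (\cite{Wic}). The estimate for the union of the singular sets is modeled on the one of O.~Chodosh, C.~Mantoulidis and F.~Schulze (\cite{CMS}) for disjoint area minimizers.

\section{Hypotheses and the main results}
We assume:
\begin{itemize}
\item[(A1)] $W\in C^\infty(\R)$, $W\geq0$, $W>0$ on $(-1,1)$, $W(\pm1)=0$ and $W''(\pm1)>0$.
\item[(A2)] $\e_i\to0^+$, $u_i\in C^\infty(\O)$ and $|u_i|\leq1$.
\item[(A3)] $u=u_i$ is a stable critical point of $E_\e$ for $\e=\e_i$; that is, $\e^2\Delta u=W'(u)$ and
\begin{equation}\label{stab}
\int\e^2|\nabla\psi|^2+W''(u)\psi^2\geq0\qquad\mbox{for all }\psi\in C^1_c(\O).
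\end{equation}
\end{itemize}
Numbers $\frac34<\a<\b<1$, depending only on $n$ and $W$, will be fixed in Section~\ref{secdec}. An \emph{interface} of $u$ in an open set $U$ is a connected component of $U\cap\{|u|<\b\}$.

We use the standard notation for $(n-1)$-varifolds (\cite{Simon}). Thus $\|V\|$ is the weight of $V$, and $|M|$ is the multiplicity 1 varifold of a hypersurface $M$. The set $\reg V$ consists of the points near which $\spt\|V\|$ is a smooth embedded hypersurface, and $\sing V=\spt\|V\|\setminus\reg V$. To a union $\G$ of interfaces of $u$ we associate the varifold
\[
V_\G=\int_{-1/2}^{1/2}\big|\G\cap\{u=t\}\big|\,dt .
\]
Closed sets $K_i$ \emph{converge} to $K$ in $\O$ if every point of $K$ is a limit of points $x_i\in K_i$, and every subsequential limit in $\O$ of such points lies in $K$.

\begin{thm}\label{main}
Assume (A1)--(A3). Let $\G_i$ be a union of interfaces of $u_i$ in $\O$ with $E_{\e_i}(u_i;\G_i)\leq c_1$. Then, after passing to a subsequence, $V_{\G_i}$ converges to a stationary integral varifold $V$, and $\G_i\cap\{|u_i|\leq\frac12\}$ converges to $\spt\|V\|$. The set $\sing V$ is empty if $n\leq7$, is discrete if $n=8$, and has Hausdorff dimension at most $n-8$ if $n\geq9$. Furthermore, $\reg V$ is a stable minimal hypersurface.
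\end{thm}

\begin{thm}\label{lam}
Assume (A1)--(A3), and suppose that $E_{\e_i}(u_i;\G)\leq c_1$ for each interface $\G$ of $u_i$ in $\O$. Then, after passing to a subsequence, $\{|u_i|\leq\frac12\}$ converges to a closed set $L\subset\O$, and there is a closed set $S\subset L$ such that:
\begin{itemize}
\item[(1)] $L\setminus S$ is a disjoint union of smooth stable minimal hypersurfaces, each properly embedded in $\O\setminus S$, whose second fundamental forms are locally uniformly bounded in $\O\setminus S$;
\item[(2)] $S$ is empty if $n\leq7$ and has Hausdorff dimension at most $n-8$ if $n\geq8$.
\end{itemize}
\end{thm}

\noindent{\bf Remarks:} {\bf(1)} Nothing is assumed in Theorem~\ref{main} about the interfaces outside $\G_i$. Taking $\G_i$ to be the union of all interfaces recovers the regularity theorem of \cite{TW} under (A1), (A2).

\noindent{\bf(2)} In Theorem~\ref{lam} the total energy may tend to infinity, and the theorem allows uncountably many leaves. The Simons cone shows that the number $n-8$ cannot be lowered.

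To state the decoupling theorem, let $\nu=\nabla v/|\nabla v|$ and $\B=|\nabla\nu|$ on $\{\nabla v\neq0\}$, and let $\B=0$ elsewhere. Then
\[
\B^2|\nabla v|^2=|\nabla^2v|^2-\big|\nabla|\nabla v|\big|^2\quad\mbox{a.e.},
\]
and $\B$ bounds the second fundamental form of the level sets of $v$. Put $\a'=1-(1-\a)/4$. We say that $v\in\D_\e(U)$ if $v\in W^{2,p}_{\rm loc}(U)$ for all $p<\infty$, $|v|\leq1$, and there are measurable functions $j$, $q$ such that:
\begin{itemize}
\item[(D1)] $\e^2\Delta v=W'(v)+j$, and $j=0$ unless $\a\leq|v|\leq\a'$;
\item[(D2)] $\e|\nabla v|\leq c_2(1-|v|)$, $|j|\leq c_2q$ and $0\leq q\leq c_2W(v)$;
\item[(D3)] for all $\phi\in C^2_c(U)$,
\[
\int\Big(\e\B^2|\nabla v|^2+\frac q{\e^3}\Big)\phi^2\leq\int\e|\nabla v|^2|\nabla\phi|^2+c_2\int\frac q\e\big(|\nabla\phi|^2+\e^2|\nabla^2\phi|^2\big).
\]
\end{itemize}
Here $c_2=c_2(n,W)$ is the constant in the following theorem. These conditions are preserved when $x$ and $\e$ are scaled by the same factor. With $q=0$, (D3) is the inequality of \cite{PT,SZ} for exact stable solutions.

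\begin{thm}\label{dec}
There are $\a$, $\b$ and $c_2$, depending only on $n$ and $W$, with the following property. Let $R>\e$, let $u$ be a stable critical point of $E_\e$ in $B_{R+\e}$ with $|u|\leq1$, and let $\G$ be an interface of $u$ in $B_R$. Then there is $v\in\D_\e(B_{R-\e})$ such that, in $B_{R-\e}$,
\[
\{|v|<\a\}=\G\cap\{|u|<\a\}\quad\mbox{and}\quad v=u\mbox{ on this set},
\]
and such that $E_\e(v;B_{R-\e})\leq c_2E_\e(u;\G)$.
\end{thm}

\section{Stable codimension 1 integral varifolds and the proofs of the main theorems}
Let $\S(U)$ be the class of integral $(n-1)$-varifolds $V$ in an open set $U\subset\R^n$ such that:
\begin{itemize}
\item[($\S1$)] $V$ is stationary;
\item[($\S2$)] $\int_{\reg V}|A|^2\phi^2\,d\H^{n-1}\leq\int_{\reg V}|\nabla\phi|^2\,d\H^{n-1}$ for all $\phi\in C^1_c(\reg V)$, where $A$ is the second fundamental form;
\item[($\S3$)] there is no ball in which $\spt\|V\|$ is a union of three or more $C^{1,\mu}$ hypersurfaces-with-boundary ($0<\mu<1$) meeting only along a common $C^{1,\mu}$ boundary.
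\end{itemize}

\begin{thm}[\cite{Wic}; see also \cite{SS}]\label{wic}
If $V\in\S(U)$, then $\sing V$ is empty if $n\leq7$, is discrete if $n=8$, and has dimension at most $n-8$ if $n\geq9$. A sequence in $\S(U)$ with locally bounded mass has a subsequence converging to some $V\in\S(U)$. Near each point of $\reg V$, its members are eventually sums of disjoint smooth graphs, which converge smoothly.
\end{thm}

\begin{thm}[\cite{Ilmanen}]\label{ilm}
If $V_1,V_2$ are stationary integral $(n-1)$-varifolds in $\R^n$ ($n\geq3$) and $\H^{n-3}(\spt\|V_1\|\cap\spt\|V_2\|)=0$, then their supports are disjoint.
\end{thm}

We shall prove the next three propositions in Sections~\ref{seclim} and~\ref{secstr}. Let $\sigma=\int_{-1}^1\sqrt{2W}$.

\begin{prop}\label{limit}
Let $v_i\in\D_{\e_i}(U)$, with $\e_i\to0^+$ and $E_{\e_i}(v_i;U)$ bounded. After passing to a subsequence, there is an integral varifold $V$ satisfying $(\S1)$ and $(\S2)$ such that:
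\begin{itemize}
\item[(a)] the energy measures of $v_i$ converge to $\sigma\|V\|$;
\item[(b)] $\int_{-1/2}^{1/2}|\{v_i=t\}|\,dt\to V$;
\item[(c)] there are smooth level sets $\Sigma_i=\{v_i=t_i\}$, $|t_i|<\frac12$, such that $|\Sigma_i|\to V$ and the measures $|A_{\Sigma_i}|\,d\H^{n-1}$ on $\Sigma_i$ converge to $f\|V\|$ for some $f\in L^2_{\rm loc}(\|V\|)$.
\end{itemize}
\end{prop}

\begin{prop}\label{density}
There are $c_3,R_0>0$, depending only on $n$ and $W$, such that if $v\in\D_\e(B_r(x))$, $r\geq R_0\e$ and $|v(x)|\leq\a'$, then $E_\e(v;B_r(x))\geq c_3r^{n-1}$.
\end{prop}

\begin{prop}\label{struct}
Let $\Sigma_i$ be smooth properly embedded hypersurfaces of $U$. Suppose that $|\Sigma_i|$ converges to a stationary integral varifold $V$, and that $|A_{\Sigma_i}|\,d\H^{n-1}\to f\|V\|$ with $f\in L^2_{\rm loc}(\|V\|)$. Then $V$ satisfies $(\S3)$.
\end{prop}

\noindent\emph{Proof of Theorem~\ref{main}}. We may take $\O=B_1$. Since $W(u_i)\geq c>0$ on $\G_i$, the volume of $\G_i$ is at most $C\e_i$. Since $\e_i|\nabla u_i|$ is locally bounded, the $V_{\G_i}$ have locally bounded mass, and a subsequence converges to some $V$.

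Fix $\rho<R<1$. Consider the components $\G$ of $\G_i\cap B_R$ which meet $B_\rho\cap\{|u_i|\leq\frac12\}$. By Theorem~\ref{dec} and Proposition~\ref{density}, each satisfies $E_{\e_i}(u_i;\G)\geq c(R-\rho)^{n-1}$ for large $i$. So their number is bounded, and along a further subsequence it equals a fixed $N$. Let $v_i^1,\dots,v_i^N$ be the functions given by Theorem~\ref{dec}. Proposition~\ref{limit} yields varifolds $V^1,\dots,V^N$ and hypersurfaces $\Sigma_i^1,\dots,\Sigma_i^N$. By (b), $V=\sum_aV^a$ in $B_\rho$, so $V$ is stationary and integral there.

By the constancy theorem, each component of $\reg V\cap B_\rho$ is an open subset of some $\reg V^a$. Hence $V$ satisfies $(\S2)$ in $B_\rho$. The $\Sigma_i^a$ lie in different interfaces, so their union is embedded, and Proposition~\ref{struct} gives $(\S3)$. As $\rho$ is arbitrary, $V\in\S(\O)$, and Theorem~\ref{wic} applies.

Every point of $\spt\|V\|$ is a limit of points of $\G_i\cap\{|u_i|\leq\frac12\}$, because $V_{\G_i}\to V$. The converse follows from Proposition~\ref{density} and (a). \hfill$\Box$

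For Theorem~\ref{lam} we first note the following.
\begin{equation}\label{cross}
\begin{minipage}{0.85\textwidth}
If $V\in\S(U)$ and $\spt\|V\|$ contains two smooth minimal hypersurfaces through a point $x$, then they coincide near $x$.
\end{minipage}
\end{equation}
Otherwise, by the maximum principle, each has points on both sides of the other near $x$. Their intersection then has positive $\H^{n-2}$ measure, and by unique continuation it lies in $\sing V$. This contradicts Theorem~\ref{wic}.

\begin{lemma}\label{split}
Let $\C,\C'\in\S(\R^n)$ be cones with vertices $0\in\sing\C$ and $y\in\sing\C'$, and suppose that $\C+\C'\in\S(\R^n)$. Then $\spt\|\C\|$ is invariant under translation along $y$.
\end{lemma}

\noindent{\it Proof}. Necessarily $n\geq8$. The regular part of any cone in $\S(\R^n)$ is connected. Indeed, as the singular set is small, each component of the regular part defines a stationary integral varifold. The supports of two of these would meet only in the singular set, but both would contain the vertex, contrary to Theorem~\ref{ilm}.

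Let $\C''$ be the translate of $\C'$ with vertex $0$. The cone $\C+\C''$ is a limit of dilations of $\C+\C'$, so it belongs to $\S(\R^n)$. By connectedness and the constancy theorem, $\C$ and $\C''$ have the same support. Put $M=\reg\C$. By scaling, for every $s>0$ some member of $\S(\R^n)$ has support containing $M\cup(M+sy)$. By \eqref{cross}, the Jacobi field $\nu_M\cdot y$ therefore does not change sign locally.

Thus $h=|\nu_M\cdot y|$ is a smooth Jacobi field, homogeneous of degree $0$, and $\Delta h+|A|^2h=0$ on the link $M\cap\partial B_1$. The singular set of the link has zero capacity, so $|A|\in L^2$ on the link by $(\S2)$. Also $|\nabla h|\leq|y||A|$. We may therefore integrate the equation and obtain $|A|^2h\equiv0$. If $h>0$, then $\C$ is a hyperplane, which is excluded. By the maximum principle, $h\equiv0$.

So $y$ is tangent to $M$. For almost every point of $M$, the line through it in the direction $y$ misses $\sing\C$ and hence lies in $M$. Taking closures proves the lemma. \hfill$\Box$

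\noindent\emph{Proof of Theorem~\ref{lam}}. Let $\F_i$ be the closure of the set consisting of $0$ and the varifolds $V_\G$, where $\G$ is an interface of $u_i$. These sets lie in a fixed compact metrizable space of varifolds. We may therefore assume that $\F_i$ converges in Hausdorff distance to a compact set $\F$. Applying the proof of Theorem~\ref{main} to single interfaces and to pairs of interfaces, we see that
\begin{equation}\label{pairs}
V\in\S(\O)\quad\mbox{and}\quad V+V'\in\S(\O)\qquad\mbox{for all }V,V'\in\F.
\end{equation}
The same theorem shows that $\{|u_i|\leq\frac12\}$ converges to $L=\bigcup_{V\in\F}\spt\|V\|$.

Let $S=\bigcup_{V\in\F}\sing V$. By the compactness of $\F$ and Theorem~\ref{wic}, $S$ is closed, it is empty if $n\leq7$, and the second fundamental forms of the members of $\F$ are locally uniformly bounded in $\O\setminus S$. By \eqref{cross} and \eqref{pairs}, the components of the sets $\spt\|V\|\setminus S$, $V\in\F$, are pairwise disjoint or equal. This proves (1).

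Now let $n\geq8$, and fix a compact set $K\subset\O$. Write $\Theta_V(x,r)$ for the density ratio of $V$ in $B_r(x)$, and $\Theta_V(x)$ for its limit as $r\to0$. For $\d>0$ and $\rho<\frac12\dist(K,\partial\O)$ let
\[
S_{\d,\rho}=\{x\in K:\ x\in\sing V\mbox{ and }\Theta_V(x,\rho)\leq\Theta_V(x)+\d\mbox{ for some }V\in\F\}.
\]
We claim that for each $\eta>0$ there is $\d>0$ with the following property: if $x\in S_{\d,\rho}$ and $r\leq\d\rho$, then $S_{\d,\rho}\cap B_r(x)$ lies within distance $\eta r$ of an $(n-8)$-dimensional affine subspace through $x$.

If not, take counterexamples $x_k,r_k,\rho_k,V_k$ with $\d_k\to0$, and dilate by $1/r_k$ about $x_k$. By the monotonicity formula and Theorem~\ref{wic}, a subsequence of the dilated $V_k$ converges to a cone $\C\in\S(\R^n)$ with $0\in\sing\C$. The directions along which $\spt\|\C\|$ is invariant form a subspace $P\subset\sing\C$, so $\dim P\leq n-8$. There are points $x_k'\in S_{\d_k,\rho_k}\cap B_{r_k}(x_k)$ at distance at least $\eta r_k$ from $x_k+P$. The corresponding dilated varifolds $V_k'$ subconverge to a cone $\C'$ which is singular at its vertex $y$, and $y\notin P$. By \eqref{pairs}, $\C+\C'\in\S(\R^n)$. This contradicts Lemma~\ref{split} and proves the claim.

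By the claim, $S_{\d,\rho}\cap B_r(x)$ is covered by $C(n)\eta^{8-n}$ balls of radius $4\eta r$ centered in $S_{\d,\rho}$. Iterating, we get $\dim S_{\d,\rho}\leq n-8+\gamma(\eta)$, where $\gamma(\eta)\to0$ as $\eta\to0$. For each $\d$, the set $S\cap K$ is a countable union of sets $S_{\d,\rho}$. This proves (2). \hfill$\Box$

\section{Decoupling of the interfaces}\label{secdec}
In this section we prove Theorem~\ref{dec}. By scaling we may assume $\e=1$. Write $B=B_R$. Elliptic estimates give $|\nabla u|\leq K=K(n,W)$ in $B$.

Let $\lambda_\pm=W''(\pm1)$ and $\lambda=\min\{\lambda_+,\lambda_-\}$. Fix $\d\in(0,\frac14)$ such that
\begin{equation}\label{convex}
\tfrac9{10}\lambda_\pm\leq W''(t)\leq\tfrac{11}{10}\lambda_\pm\qquad\mbox{for }1-2\d\leq\pm t\leq1 .
\end{equation}
We shall choose $\a\in(1-\d,1)$ at the end of the section. Put $\a_1=(1+\a)/2$. Given $\a$, we fix $\b$ so close to $1$ that
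\begin{equation}\label{beta}
1-\b\leq\frac{1-\a}4,\qquad j_0:=\frac{2K^2(1-\b)}{(\a_1-\a)^2}\leq\min\Big\{\frac14,\frac\lambda{10}\Big\}(1-\a).
\end{equation}
Unless stated otherwise, constants $C$, $C_1$, $C_2$ in this section depend on $n$ and $W$, but not on $\a$ or $\b$.

\begin{lemma}\label{hat}
There is a Lipschitz function $\hat u$ on $B$ with $\hat u=u$ on $\G$ and $|\hat u|=\b$ on $B\setminus\G$.
\end{lemma}

\noindent{\it Proof}. We have $|u|=\b$ on $\partial\G\cap B$. Near a point of $\partial\G\cap B$ where $u=\pm\b$, the form $1_\G\,du$ is the differential of the Lipschitz function equal to $u$ on $\G$ and to $\pm\b$ elsewhere. Thus $1_\G\,du$ is closed in $B$, and equals $d\hat u$ for a Lipschitz function $\hat u$. Since $\G$ is connected, we may arrange that $\hat u=u$ on $\G$. If $x\notin\G$, follow a segment from $x$ towards a point of $\G$ until it first meets $\overline\G$. Along this segment $\hat u$ is constant, so $|\hat u(x)|=\b$. \hfill$\Box$

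Define
\[
b(t)=(1-\b)\min\Big\{\frac{(|t|-\a)_+^2}{(\a_1-\a)^2},\,1\Big\},\qquad \mathcal C=\G\cap\{\a<|u|<\a_1\},
\]
and let $D^\pm=\{\pm\hat u>\a\}$. We introduce two Lipschitz functions on $B$:
\[
U_0=\begin{cases}\max\{u,\a\}&\mbox{on }D^+,\\ \min\{u,-\a\}&\mbox{on }D^-,\\ u&\mbox{elsewhere},\end{cases}
\qquad\quad U_1=\hat u+{\rm sgn}(\hat u)\,b(\hat u).
\]
Note that $U_0=u$ on $\G$ and $|U_1|=1$ off $\G$. Also $U_0=U_1=u$ on $B\setminus(D^+\cup D^-)$, and $\pm U_0\leq\pm U_1\leq1$ on $D^\pm$.

\begin{lemma}\label{exist}
There is a function $v$ lying between $U_0$ and $U_1$, with $v-U_1\in H^1_0(B)$, which solves $\Delta v=W'(v)+j$. Here $j=0$ outside $\mathcal C$, and $0\leq\pm j\leq j_0$ on $\mathcal C\cap D^\pm$.
\end{lemma}

\noindent{\it Proof}. Let $h(t)=\max\{-1,\min\{t,1\}\}$, and put
\[
g(x,s)=W'(s)+j_0\,1_{\mathcal C}(x)\,h\Big(\frac{s-u(x)}{b(u(x))}\Big).
\]
We check that, weakly on the open set $\{\hat u>-\a\}$,
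\begin{equation}\label{subsuper}
\Delta U_0\geq g(x,U_0),\qquad\Delta U_1\leq g(x,U_1).
\end{equation}
We have $g(x,U_0)=W'(U_0)$, and the first inequality is an equality on $\G$. On $D^+$, Kato's inequality and $W'(\a)<0$ give $\Delta U_0\geq W'(u)1_{\{u>\a\}}\geq W'(U_0)$.

For the second inequality, write $U_1=\Phi(\hat u)$, where $\Phi(t)=t+b(t)$ on $(-\a,\b]$ and $\Phi=1$ on $[\b,\infty)$. The two corners of $\Phi$ are concave, so $\Phi''\leq j_0K^{-2}1_{(\a,\a_1)}$ as a measure. Hence
\[
\Delta U_1\leq1_\G\,\Phi'(u)W'(u)+j_01_{\mathcal C}.
\]
On $(\a,\b)$ we have $\Phi'\geq1$ and $W'<0$, and $W'$ increases on $[\a,1]$. So $\Phi'(u)W'(u)\leq W'(U_1)$ on $\G$. Off $\G$ we have $W'(U_1)=0$. Since $g(x,U_1)=W'(U_1)+j_01_{\mathcal C}$, this proves \eqref{subsuper}.

On $\{\hat u<\a\}$ the reversed inequalities hold, by the same argument. Thus $\min\{U_0,U_1\}$ is a weak subsolution and $\max\{U_0,U_1\}$ a weak supersolution of $\Delta v=g(x,v)$ in $B$. The function $g$ is Carath\'eodory and bounded for $|s|\leq1$. By the method of sub- and supersolutions (\cite[Theorem~I.2.4]{Struwe}), there is a solution between them with boundary values $U_1$. The sign of $j=g(x,v)-W'(v)$ is as stated, because $\pm(v-u)\geq0$ on $D^\pm$. \hfill$\Box$

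We record the basic properties of $v$. It lies in $W^{2,p}_{\rm loc}(B)$ for all $p<\infty$. We have $v=u$ on $\G\cap\{|u|\leq\a\}$, and $\pm v\geq\a$ on $D^\pm$. By \eqref{beta},
\begin{equation}\label{collar}
\tfrac14(1-\a)\leq1-|v|\leq1-\a,\quad|v-u|\leq1-\a,\quad|j|\leq1-|v|\qquad\mbox{on }\mathcal C .
\end{equation}
This gives (D1). It also gives $|\Delta(1\pm v)|\leq C(1\pm v)$. The Harnack inequality and the interior gradient estimate then yield
\begin{equation}\label{grad}
|\nabla v|\leq C(1-|v|)\qquad\mbox{in }B_{R-1}.
\end{equation}

Next we test the equation with $v-U_1$. Off $\G$ we have $\nabla U_1=0$ and $W'(v)(v-U_1)\geq\frac9{10}\lambda(1-|v|)^2$. On $\G$ the functions $\nabla U_1$ and $(W'(v)+j)(v-U_1)$ are bounded. Hence $E_1(v;B)$ is at most $C$ times the volume of $\G$. As $W(u)\geq c(\b)>0$ on $\G$, the energy bound of Theorem~\ref{dec} follows.

It remains to transfer stability from $u$ to $v$. The error in doing so is measured by
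\[
m=\min\{|v-u|,\d\}\,(1-|v|)^2 .
\]
The next lemma shows that it is of second order in $1-\a$ relative to the forcing. Throughout, $\phi\in C^2_c(B_{R-1})$ and $[\phi]=|\nabla\phi|^2+|\nabla^2\phi|^2$.

\begin{lemma}\label{err}
$\displaystyle\int m\phi^2\leq C_2(1-\a)^2\int|j|\phi^2+C\int m[\phi]$.
\end{lemma}

\noindent{\it Proof}. The function $m$ vanishes outside $D^+\cup D^-$. We treat $D^+$; the argument for $D^-$ is the same. Let $z=(v-u)1_{D^+}\geq0$. It equals $v-u$ on $\{\hat u>0\}$ and vanishes on $\{\hat u<\a\}$, so $z\in W^{2,p}_{\rm loc}(B)$. At points of $D^+$ where $z<\d$ we have $u>1-2\d$, so \eqref{convex} applies between $u$ and $v$. By Kato's inequality, $\bar z=\min\{z,\d\}$ therefore satisfies
\[
\Delta\bar z\leq\tfrac{11}{10}\lambda_+\bar z+j1_{D^+}\qquad\mbox{in }B .
\]
Let $\tau=1-v$. On $D^+$ we have $\Delta\tau\geq\frac9{10}\lambda_+\tau-j$, and hence
\[
\Delta\tau^2\geq\tfrac95\lambda_+\tau^2-2j\tau .
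\]
Testing the inequality for $\bar z$ with $\tau^2\phi^2$ and using \eqref{grad}, we obtain
\[
\tfrac7{10}\lambda_+\int\bar z\tau^2\phi^2\leq\int_{D^+}j(\tau^2+2\bar z\tau)\phi^2+C\int\bar z\tau^2\big(|\phi||\nabla\phi|+|\nabla\phi|^2+|\phi||\nabla^2\phi|\big).
\]
By \eqref{collar}, $\tau^2+2\bar z\tau\leq3(1-\a)^2$ on $\mathcal C\cap D^+$. Young's inequality completes the proof. \hfill$\Box$

We now take $\psi=|\nabla v|\phi$ in \eqref{stab}. Differentiating the equation for $v$ with respect to $x_k$, testing with $\phi^2v_{x_k}$ and summing over $k$, we find
\[
\int|\nabla\psi|^2+W''(v)\psi^2=\int|\nabla v|^2\big(|\nabla\phi|^2-\B^2\phi^2\big)+\int j\big(\phi^2\Delta v+2\phi\nabla\phi\cdot\nabla v\big).
\]
On $\mathcal C$ the functions $j$ and $W'(v)$ have opposite signs. By \eqref{convex}, \eqref{beta} and \eqref{collar},
\[
j\Delta v=jW'(v)+j^2\leq-\big(\tfrac9{40}-\tfrac1{10}\big)\lambda(1-\a)|j|=-\tfrac18\lambda(1-\a)|j| .
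\]
This gain is of \emph{first} order in $1-\a$. By \eqref{collar} and \eqref{grad},
\[
2|j\phi\nabla\phi\cdot\nabla v|\leq\tfrac1{32}\lambda(1-\a)|j|\phi^2+C|j||\nabla\phi|^2 .
\]
Finally, $|v-u|\leq(2/\d)\min\{|v-u|,\d\}$, so \eqref{grad} gives $|W''(u)-W''(v)|\psi^2\leq C_1m\phi^2$. Thus \eqref{stab} implies
\[
\int\Big(\B^2|\nabla v|^2+\tfrac3{32}\lambda(1-\a)|j|\Big)\phi^2\leq\int|\nabla v|^2|\nabla\phi|^2+C\int|j||\nabla\phi|^2+C_1\int m\phi^2 .
\]
Add to this $C_1+1$ times the inequality of Lemma~\ref{err}, and fix $\a$ so that $(C_1+1)C_2(1-\a)\leq\lambda/32$. We obtain (D3) with
\[
q=\tfrac1{16}\lambda(1-\a)|j|+m
\]
and with $c_2=c_2(n,W)$. Since $W(t)\geq c(1-|t|)^2$ on $[-1,1]$, (D2) follows from \eqref{collar} and \eqref{grad}. This completes the proof of Theorem~\ref{dec}. \hfill$\Box$

\section{Limits of decoupled interfaces}\label{seclim}
Let $v\in\D_\e(U)$. On a ball where $|v|>\a'$, (D1) and \eqref{convex} give $\e^2\Delta(1-|v|)\geq\frac9{10}\lambda(1-|v|)$. Comparison with a sum of hyperbolic cosines shows that
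\begin{equation}\label{decay}
1-|v(x)|\leq C\exp\big(-c\,\e^{-1}\dist(x,\{|v|\leq\a'\}\cup\partial U)\big).
\end{equation}

\noindent\emph{Proof of Proposition~\ref{limit}}. We omit the index $i$ and write $w=|\nabla v|$. Estimates are understood on compact subsets of $U$, and we pass to subsequences freely.

\emph{Step 1: stationarity.} By (D2), $\int q\leq C\e$. So (D3) gives
\begin{equation}\label{bounds}
\int\e\B^2w^2\leq C,\qquad\int|j|+q\leq C\e^3 .
\end{equation}
By (D2), each point of $\{|v|\leq\a'\}$ is the center of a ball of radius $c\e$ on which $W(v)\geq c$. Hence \eqref{decay} and the energy bound give
\begin{equation}\label{L1}
\int(1-|v|)\leq C\e .
\end{equation}
The discrepancy $\xi=\e w^2/2-W(v)/\e$ satisfies
\[
\nabla\xi=\e(\nabla^2v\,\nabla v-\Delta v\,\nabla v)+\e^{-1}j\nabla v,\qquad|\nabla\xi|\leq C\e w^2\B+C\e^{-2}|j| .
\]
So $\xi$ is locally bounded in $W^{1,1}$. Since $|\xi|\leq C(1-|v|)^2/\e$, \eqref{L1} shows that $\xi\to0$ in measure. Therefore $\xi\to0$ in $L^1_{\rm loc}$.

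Define $V$ by letting $\sigma V$ be the limit of the varifolds $\varphi\mapsto\int\varphi(x,\nu^\perp)\,\e w^2dx$. Then (a) holds. The tensor $T=\e w^2(I-\nu\otimes\nu)-\xi I$ has divergence $-\e^{-1}j\nabla v$, which tends to $0$ in $L^1_{\rm loc}$ by \eqref{bounds}. Hence $V$ is stationary.

\emph{Step 2: the area of the level sets.} For $\phi\in C^1_c(U)$ let $F(t)=\int_{\{v=t\}}\e w\phi\,d\H^{n-1}$. Multiplying (D1) by $\e^{-1}k(v)\phi$, where $k$ is Lipschitz, and using (D2), \eqref{bounds} and \eqref{L1}, we get
\begin{equation}\label{ktest}
\Big|\int\big(k'(v)\e w^2+\e^{-1}k(v)W'(v)\big)\phi\Big|\leq C\e\sup|k| .
\end{equation}
Let $k$ be supported in a fixed compact interval of $(-1,1)$. Substituting $\e^{-1}W=\e w^2/2-\xi$ and using the co-area formula, we find
\[
\Big|\int\Big(k'+\frac{W'}{2W}k\Big)F\,dt\Big|\leq o(1)\sup|k| .
\]
Thus the total variation of $F/\sqrt{2W}$ on that interval tends to $0$.

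Taking $k(t)={\rm sgn}(t)(|t|-1+\eta)_+$ and $\phi\geq0$ in \eqref{ktest}, and using \eqref{L1}, we also get $\int_{\{|v|>1-\eta\}}\e w^2\leq C\eta+o(1)$. Since $\int_{-1}^1F\to\sigma\|V\|(\phi)$, it follows that $F/\sqrt{2W}\to\|V\|(\phi)$ in $L^1_{\rm loc}(-1,1)$. Moreover,
\[
\int_{\{|v|<1/2\}}w\,\big|\e w-\sqrt{2W(v)}\big|\leq C\int|\xi|\to0 .
\]
By the co-area formula, we conclude that
\begin{equation}\label{levels}
\int_{-1/2}^{1/2}\Big|\int_{\{v=t\}}\phi\,d\H^{n-1}-\|V\|(\phi)\Big|\,dt\to0 .
\end{equation}

\emph{Step 3: integrality.} Let $c_0=\frac12\min_{|t|\leq1/2}\sqrt{2W(t)}$ and $Y=\{|v|<\frac12,\ \e w<c_0\}$. On $Y$ we have $|\xi|\geq c/\e$, so $Y$ has volume $o(\e)$ locally. By \eqref{bounds}, the co-area formula and the Cauchy--Schwarz inequality,
\[
\int_{-1/2}^{1/2}\int_{\{v=t\}\setminus Y}\B^2\,d\H^{n-1}dt\leq C,\qquad\int_{-1/2}^{1/2}\int_{\{v=t\}\cap Y}(1+\B)\,d\H^{n-1}dt\to0 .
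\]
The function $v$ is smooth on $\{|v|<\a\}$. By Sard's theorem, Chebyshev's inequality, \eqref{levels} and a diagonal argument, we can choose smooth level sets $\Sigma_i=\{v_i=t_i\}$ such that the weights of $|\Sigma_i|$ converge to $\|V\|$ and, on each compact set,
\[
\limsup_i\int_{\Sigma_i\setminus Y}|A|^2<\infty,\qquad\int_{\Sigma_i\cap Y}|A|\to0 .
\]
By Allard's compactness theorem (\cite{Allard}), $|\Sigma_i|$ converges to an integral varifold with weight $\|V\|$. The stationary varifold $V$ thus has density at least $1$ almost everywhere. By Allard's rectifiability theorem it is rectifiable, so it equals this integral varifold.

The Cauchy--Schwarz inequality shows that the limit of $|A|\,d\H^{n-1}$ is a bounded functional on $L^2(\|V\|)$ over each compact set. This proves (c). Any limit of the varifolds in (b) has weight $\|V\|$ by \eqref{levels}. It is also bounded by a multiple of $V$, since $w\leq\e w^2/c_0$ on $\{|v|<\frac12\}\setminus Y$. As $V$ is rectifiable, (b) follows.

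\emph{Step 4: stability.} Let $\kappa$ be the limit of the measures $\e\B^2w^2dx$. By \eqref{bounds}, the last term in (D3) tends to $0$, so
\begin{equation}\label{kappa}
\int\phi^2d\kappa\leq\sigma\int|\nabla\phi|^2d\|V\|\qquad\mbox{for }\phi\in C^2_c(U).
\end{equation}
We claim that $\kappa\geq\sigma|A|^2\|V\|$ on $\reg V$. Work in a small ball in which $\spt\|V\|$ is a smooth hypersurface, and extend its normal to a smooth unit field $N$. Let $Z$ be a smooth compactly supported symmetric matrix field with $ZN=0$, and put
\[
X=(\nu\cdot N)\big(Z\nu-(\nu\cdot Z\nu)\nu\big).
\]
The field $w^2X$ is a $C^1$ function of $(x,\nabla v)$, so its divergence has integral zero. Let $\{e_a\}$ be an orthonormal basis of $\nu^\perp$. We have $X\perp\nu$, and the component of $\nabla\log w$ orthogonal to $\nu$ is $\nabla_\nu\nu$. Therefore
\[
w^{-2}\,{\rm div}(w^2X)=(\nu\cdot N)\sum_a\big(e_a\cdot Z\nabla_{e_a}\nu+e_a\cdot(\nabla_{e_a}Z)\nu\big)+O\big(|Z\nu|(1+\B)\big).
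\]
Multiply by $\e w^2$ and integrate. The error term tends to $0$, by \eqref{bounds} and because $\int|Z\nu|^2\e w^2\to\sigma\int|ZN|^2d\|V\|=0$. The terms containing $\nabla Z$ are even in $\nu$. By varifold convergence and $ZN=0$, they converge to $-\sigma\int\langle Z,A\rangle\,d\|V\|$, where $A$ is the tangential part of $\nabla N$. Hence
\[
\sigma\int\langle Z,A\rangle\,d\|V\|\leq\limsup\int|Z|\,\B\,\e w^2 .
\]
Taking $Z=\phi^2A$, suitably extended, and using the Cauchy--Schwarz inequality proves the claim.

The multiplicity of $V$ is constant on each component of $\reg V$. So $(\S2)$ follows from \eqref{kappa} on extending test functions with zero normal derivative. \hfill$\Box$

\noindent\emph{Proof of Proposition~\ref{density}}. Take $\e=1$ and $x=0$. Let $e$ be the energy density of $v$, and put $\theta(y,\rho)=\rho^{1-n}\int_{B_\rho(y)}e$. We first make two observations, valid for a sufficiently small $\d_0=\d_0(n,W)$.

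First, there is $\rho_0\geq1$ such that
\begin{equation}\label{halve}
\rho\geq\rho_0\ \mbox{ and }\ \theta(y,2\rho)\leq\d_0\quad\Longrightarrow\quad\theta(y,\rho)\leq\d_0 .
\end{equation}
Otherwise, rescaling and Proposition~\ref{limit} give a stationary integral varifold in $B_2$ whose support meets $\overline{B_1}$ and whose mass is at most $2^{n-1}\d_0/\sigma$. For small $\d_0$ this contradicts the monotonicity formula.

Second, consider an entire solution of $\Delta U=W'(U)$ with $|U|\leq1$ and $|U(0)|\leq\a'$. By Modica's monotonicity formula (\cite{Modica2}) and the gradient bound, its energy in $B_\rho$ is at least $c\rho^{n-1}$ for all $\rho\geq1$. Take $\d_0<c/2$. By (D1) and compactness in $C^1_{\rm loc}$, there are $\rho_1,\d_1>0$ such that
\begin{equation}\label{bad}
|v(y)|\leq\a'\ \mbox{ and }\int_{B_{\rho_1}(y)}|j|\leq\d_1\quad\Longrightarrow\quad\theta(y,\rho)>\d_0\ \mbox{ for all }\rho\in[\rho_0,2\rho_0].
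\end{equation}

Now suppose that $v\in\D_1(B_{2r})$, with $r$ large and $\theta(0,2r)\leq2^{1-n}\d_0$. Each $y\in B_r$ has $\theta(y,r)\leq\d_0$. By \eqref{halve}, it has $\theta(y,\rho)\leq\d_0$ for some $\rho\in[\rho_0,2\rho_0]$. So \eqref{bad} gives
\begin{equation}\label{allbad}
\int_{B_{\rho_1}(y)}|j|>\d_1\qquad\mbox{for all }y\in B_r\cap\{|v|\leq\a'\}.
\end{equation}
Together with \eqref{decay} and (D2), this yields
\[
e(x)\leq C\int_{B_{2r}}\exp(-c|x-y|)\,|j(y)|\,dy+C\exp(-cr)\qquad\mbox{for }x\in B_{r/2}.
\]
Let $\phi=\zeta(x/r)\exp\big(-\sqrt{1+|x|^2}/\ell\big)$, where $\ell\geq\max\{1,4/c\}$, $\zeta\in C^\infty_c(B_{1/2})$ and $\zeta=1$ on $B_{1/4}$. The functions $e$ and $j$ are bounded. So (D2), (D3) and the last inequality give
\[
\int|j|\phi^2\leq\frac C{\ell^2}\int_{B_{r/4}}e\phi^2+Cr^n\exp\Big(-\frac r{2\ell}\Big)\leq\frac C{\ell^2}\int|j|\phi^2+Cr^n\exp\Big(-\frac r{2\ell}\Big),
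\]
with $C$ independent of $\ell$ and $r$. Fix $\ell$ so that $C/\ell^2\leq\frac12$. For all sufficiently large $r$ we then have $\int_{B_{\rho_1}}|j|\leq\d_1$, and so $|v(0)|>\a'$ by \eqref{allbad}. This proves the proposition with $c_3=2^{1-n}\d_0$. \hfill$\Box$

\section{Structural condition for the limit-interfaces}\label{secstr}
It remains to prove Proposition~\ref{struct}. Let
\[
Z=\Big\{x:\ \limsup_{r\to0}r^{3-n}\int_{B_r(x)}f^2\,d\|V\|>0\Big\}.
\]
A standard covering argument gives $\H^{n-2}(Z)=0$. For $x\notin Z$, the Cauchy--Schwarz inequality and the monotonicity formula give $\int_{B_r(x)}f\,d\|V\|=o(r^{n-2})$.

Suppose that $(\S3)$ fails. By the Hopf boundary point lemma, the hypersurfaces-with-boundary meet transversely (see \cite[Section~3]{TW}). Choose a point $x\notin Z$ of their common boundary. After a rotation, the tangent cone $\C$ of $V$ at $x$ has support $P\times\R^{n-2}$. Here $P\subset\R^2$ is the union of the rays through distinct points $p_1,\dots,p_k$, with $|p_l|=\frac12$ and $k\geq3$. Rescaling and passing to a diagonal sequence, we may assume that
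\begin{equation}\label{flat}
|\Sigma_i|\to\C\ \mbox{ in }B_4,\qquad\int_{\Sigma_i\cap B_4}|A|\to0 .
\end{equation}

Write points as $(y,z)\in\R^2\times\R^{n-2}$, and let $\nu$ be the unit normal of $\Sigma_i$. For a.e.\ $z$ in the unit ball $B_1^{n-2}$, the slice $\ell^i_z=\Sigma_i\cap(B_1^2\times\{z\})$ is a properly embedded $1$-manifold in the unit disc. Let $\nu'$ be the $\R^2$-component of $\nu$. The curvature $\varkappa$ of the slice satisfies $|\varkappa|\leq|A|/|\nu'|$, and the Jacobian of the projection $\Sigma_i\to\R^{n-2}$ is $|\nu'|$. So \eqref{flat} and the co-area formula give
\begin{equation}\label{slice}
\int_{B_1^{n-2}}\int_{\ell^i_z}\big(|\varkappa|+\dist(y,P)\big)\,ds\,dz\to0 .
\end{equation}

Fix $\rho<\frac14$ so small that each closed disc $\overline{B^2_\rho(p_l)}$ meets only one ray. We claim that, for each $l$, the set of $z\in B_1^{n-2}$ for which $\ell^i_z$ misses $B^2_\rho(p_l)$ has measure tending to $0$. For $n=2$ this simply says that $\Sigma_i$ meets the disc, which is clear.

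Let $n\geq3$. Let $N\in\R^2$ be a unit normal to $p_l$, and let $0\leq\chi\in C^1_c(B^2_\rho(p_l))$ with $\chi(p_l)>0$. For a unit vector $\omega\in\R^{n-2}$ and $\zeta\in C^1_c(B_1^{n-2})$, the field
\[
\chi(y)\zeta(z)\,(\nu\cdot N)\big((\nu\cdot N)\omega-(\nu\cdot\omega)N\big)
\]
is tangent to $\Sigma_i$ and does not depend on the sign of $\nu$. By the divergence theorem and \eqref{flat},
\[
\Big|\int_{\Sigma_i}\chi\,(\nu\cdot N)^2\,\partial_\omega\zeta\Big|\leq C\sup|\zeta|\int_{\Sigma_i\cap B_2}\big(|A|+|\nu\cdot\omega|\big)=o(1)\sup|\zeta| .
\]
Hence the projection to $B_1^{n-2}$ of the measure $\chi(\nu\cdot N)^2d\H^{n-1}$ on $\Sigma_i$ is a $BV$ function whose total variation tends to $0$. By the Poincar\'e inequality and \eqref{flat}, it converges in $L^1$ to a positive constant. It vanishes at almost every $z$ for which $\ell^i_z$ misses $B^2_\rho(p_l)$. The claim follows.

By \eqref{slice} and the claim, we may choose $z_i$ such that the inner integral in \eqref{slice} tends to $0$ and, for each $l$, some component $\gamma^i_l$ of $\ell^i_{z_i}$ meets $B^2_\rho(p_l)$. The total curvature of $\gamma^i_l$ tends to $0$, so it is a properly embedded arc. After passing to a subsequence, it converges in $C^1$ to a chord of the unit disc. This chord lies in $P$ and meets $\overline{B^2_\rho(p_l)}$, so it is the diameter through $p_l$.

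Since $k\geq3$, two of these diameters cross transversely. For large $i$ the corresponding arcs are then distinct components of $\ell^i_{z_i}$ which intersect. This contradiction completes the proof of Proposition~\ref{struct}. \hfill$\Box$

\begin{thebibliography}{99}
\bibitem{Allard} W.~K.~Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem{CFFFS} H.~Chan, X.~Fern\'andez-Real, A.~Figalli, E.~Florit-Simon, J.~Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.
\bibitem{CM} O.~Chodosh, C.~Mantoulidis, \emph{Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. 191 (2020), 213--328.
\bibitem{CMS} O.~Chodosh, C.~Mantoulidis, F.~Schulze, \emph{Improved generic regularity of codimension-1 minimizing integral currents}, arXiv:2306.13191.
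\bibitem{DP} A.~De Rosa, A.~Pigati, \emph{Anisotropic min-max via phase transitions}, preprint, 2025.
\bibitem{FS} E.~Florit-Simon, J.~Serra, \emph{On stable solutions to the Allen--Cahn equation with bounded energy density in $\R^4$}, arXiv:2509.02739.
\bibitem{Guaraco} M.~A.~M.~Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018), 91--133.
\bibitem{HT} J.~Hutchinson, Y.~Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. 10 (2000), 49--84.
\bibitem{Ilmanen} T.~Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. 4 (1996), 443--467.
\bibitem{KS} R.~Kohn, P.~Sternberg, \emph{Local minimisers and singular perturbations}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989), 69--84.
\bibitem{L1} Y.~Liu, T.~Luo, K.~Wang, J.~Wei, Y.~Wei, K.~Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.
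\bibitem{L2} Y.~Liu, T.~Luo, K.~Wang, J.~Wei, Y.~Wei, K.~Wu, \emph{Sheeting property and rigidity for stable solutions to the Allen--Cahn equation}, arXiv:2610.08499.
\bibitem{LZ} Z.~Long, W.~Zou, \emph{On the Allen--Cahn equation}, arXiv:2610.28080.
\bibitem{Modica} L.~Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. 98 (1987), 123--142.
\bibitem{Modica2} L.~Modica, \emph{Monotonicity of the energy for entire solutions of semilinear elliptic equations}, in: Partial differential equations and the calculus of variations, Vol. II, Birkh\"auser, 1989, 843--850.
\bibitem{OpenAI} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint, 2026, github.com/openai/math.
\bibitem{PT} P.~Padilla, Y.~Tonegawa, \emph{On the convergence of stable phase transitions}, Comm. Pure Appl. Math. 51 (1998), 551--579.
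\bibitem{SS} R.~Schoen, L.~Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.
\bibitem{Simon} L.~Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. 3, 1983.
\bibitem{Sternberg} P.~Sternberg, \emph{The effect of a singular perturbation on nonconvex variational problems}, Arch. Rational Mech. Anal. 101 (1988), 209--260.
\bibitem{SZ} P.~Sternberg, K.~Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. 141 (1998), 375--400.
\bibitem{Struwe} M.~Struwe, \emph{Variational methods}, 4th ed., Springer, 2008.
\bibitem{T} Y.~Tonegawa, \emph{On stable critical points for a singular perturbation problem}, Comm. Anal. Geom. 13 (2005), 439--459.
\bibitem{TW} Y.~Tonegawa, N.~Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. 668 (2012), 191--210.
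\bibitem{WW} K.~Wang, J.~Wei, \emph{Second order estimate on transition layers}, Adv. Math. 358 (2019), 106856.
\bibitem{Wic} N.~Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014), 843--1007.
\end{thebibliography}
\end{document}
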